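# Core overflow and logarithmic halo in the critical collapse of self-gravitating Langevin particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the halo produced by the collapse of the generalized Smoluchowski–Poisson system, or generalized Keller–Segel model, at the critical index $n=d/(d-2)$ in every dimension $d\ge3$. For every radially nonincreasing solution of supercritical mass, the final density around the Dirac peak is either smaller than $r^{-d}$ by a power of $r$, or asymptotic to $C_d\,r^{-d}|\ln r|^{-(3d-2)/(d+2)}$. The constant $C_d$ is universal and is given by two ordinary differential equations. In the second case the peak carries the largest mass $M_2$ of a nonincreasing self-similar solution, which exceeds the critical mass $M_c$. We also obtain the logarithmic correction to the central density. This regime occurs for every uniform ball of mass $M>M_2$, and for every smooth nonincreasing initial shape at low enough temperature.

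## I. INTRODUCTION

Overdamped particles with Newtonian attraction and polytropic pressure obey the generalized Smoluchowski–Poisson (GSP) system [1]. The same equations describe chemotaxis with density-dependent diffusion. At the index $n=d/(d-2)$ there is a critical mass $M_c$, analogous to Chandrasekhar's limit. Solutions are global for $M\le M_c$, and can collapse in finite time for $M>M_c$ [2–4].

In $d=2$, radial collapse is now understood in detail [5–8]. In $d\ge3$, Sire and Chavanis [2] proposed a similar picture from simulations and scaling arguments. In it, a Lane–Emden core shrinks to a Dirac peak of mass $M_c$. The core is surrounded by a "pseudo self-similar" halo, whose apparent exponent drifts slowly towards $d$. The law of this drift was left undetermined. Yao and Bertozzi [9] also observed nearly self-similar collapse numerically.

Blanchet and Laurençot [10] constructed exactly self-similar solutions with no halo. These exist only for $M_c<M\le M_2$, and the meaning of the second threshold $M_2$ was left open. In $d=3$ the same profiles describe the collapsing stellar cores of Goldreich and Weber [11], whose computation gives $M_2\simeq1.045\,M_c$. For linear diffusion, sharp estimates of the final profile are available [12,13]. At the critical index with $d\ge3$, we know of no derivation of the halo law, even a formal one.

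We prove such a law here (Table I). In the collapsing frame, the core lies in a potential well of finite capacity. Excess matter spills over the rim at a rate proportional to the power $n+\frac12$ of the excess. This resembles Roche lobe overflow in binary stars [14], although the dynamics and the exponent differ. The spilled matter forms the halo. Our result confirms the leading behavior $r^{-d}$ anticipated in [2], supplies its exact correction, and replaces the peak mass $M_c$ by $M_2$.

| | Scenario of [2] | Overflow regime (proved here) |
|---|---|---|
| Core | Lane–Emden polytrope | marginal self-similar profile |
| Peak mass | $M_c$ | $M_2$ |
| Halo | roughly $r^{-d}$ | $C_d\,r^{-d}\lvert\ln r\rvert^{-(3d-2)/(d+2)}$ |
| Halo in $d=3$ | apparent exponent $2.8$ | $C_3\,r^{-3}\lvert\ln r\rvert^{-7/5}$ |

*Table I. Critical collapse in $d\ge3$.*

Section II introduces the model and states the results. Section III is preparatory and identifies the core. Section IV shows that the marginal core is approached in one of two ways. Section V derives the overflow rate and the halo, and Sec. VI exhibits initial data that overflow. Three computations are left to appendices.

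## II. SELF-GRAVITATING LANGEVIN PARTICLES AT THE CRITICAL INDEX

### A. The generalized Smoluchowski–Poisson system

Let $d\ge3$ and $n=d/(d-2)$. We consider in $\mathbb R^d$
$$
\varrho_t=\nabla\cdot(\nabla P+\varrho\nabla\Phi),\qquad \Delta\Phi=\varrho,\qquad \varrho=u^n,\qquad P=\frac{u^{n+1}}{n+1}. \tag{1}
$$
In the notation of [2], $\varrho=S_d\rho$ and $G=\xi=n\Theta=1$. Increasing the mass in these units amounts to lowering the temperature at fixed mass. The mass $m(r,t)=\int_0^r\varrho\,r'^{d-1}dr'$ obeys
$$
m_t=m_r\,(u_r+m/r^{d-1}). \tag{2}
$$
The critical mass $M_c$ is the mass of the Lane–Emden steady states.

**Throughout, $\varrho_0\ge0$ is bounded, radial and nonincreasing, with finite second moment and mass $M>M_c$.** We use the following known facts.

- There is a unique weak solution on a maximal interval $[0,T)$, bounded on compact time intervals. It conserves mass, satisfies the free energy inequality and the virial identity, and is unbounded if $T<\infty$ [3,15].
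- It remains radial and nonincreasing, and Eq. (2) has a comparison principle [16].
- It is continuous for $t>0$, and up to $t=0$ on open sets where $\varrho_0$ is continuous [17]. For $t>0$ it is smooth where it is positive.

In particular, the shell enclosing a mass $\mu\in(0,M)$ lies in the positivity set. Its radius $r(\mu,t)$ obeys $r_t=-u_r-\mu/r^{d-1}$.

### B. Self-similar profiles

Set $\lambda=[d(T-t)]^{1/d}$, $y=r/\lambda$, $\tau=-\ln\lambda$ and $U=\lambda^{d-2}u$. We keep the letters $m$ and $P$ for the rescaled mass and pressure. Then
$$
m_\tau=-m_y\,v,\qquad m_y=y^{d-1}U^n,\qquad v=y-U_y-m/y^{d-1}, \tag{3}
$$
$$
U_\tau=\frac Un(\Delta U+U^n-d)-U_y\,v. \tag{4}
$$
Profiles with $v=0$ solve
$$
\Delta U_a+U_a^n=d,\qquad U_a(0)=a,\qquad U_a'(0)=0. \tag{5}
$$

The following is proved in Sec. 3 of [10]. There is $a_c$ such that $U_a$ has a first zero $R_a$ exactly when $a\ge a_c$, and then $U_a'<0$ on $(0,R_a)$. This zero is simple for $a>a_c$ and double for $a=a_c$. The radius $R_a$, and hence the enclosed mass $\mathcal M(a)$, is continuous on $[a_c,\infty)$. Finally, $\mathcal M(a)\to M_c$ as $a\to\infty$.

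We extend $U_a$ by zero beyond $R_a$ and write $m_a$ for its mass profile. On the support of $U_a$, put
$$
\phi_a=\partial_aU_a,\qquad \psi_a=\partial_am_a=-y^{d-1}\phi_a'.
$$
Appendix A shows that
$$
\phi_a(R_a)<0,\qquad \psi_a(R_a)<0\qquad(a\ge a_c). \tag{6}
$$
Since $\mathcal M'(a)=\psi_a(R_a)$, the map $\mathcal M$ is a decreasing bijection onto $(M_c,M_2]$, where $M_2=\mathcal M(a_c)$.

We call $Q=U_{a_c}$ the *marginal profile*, and write $Y,\phi,\psi$ for $R_{a_c},\phi_{a_c},\psi_{a_c}$. Equations (3) and (5) give $Y^d=M_2$ and $Q\simeq\frac d2(Y-y)^2$ as $y\uparrow Y$.

### C. The overflow profile

For $\kappa>0$ and $h\in\mathbb R$, consider
$$
W_h'=\zeta-\kappa W_h^{-n},\qquad W_h-\zeta^2/2\to h\quad(\zeta\to-\infty). \tag{7}
$$
The equivalent equation $W_h=\zeta^2/2+h-\kappa\int_{-\infty}^\zeta W_h^{-n}$ is a contraction near $-\infty$. It defines a unique maximal positive solution, continuous in $h$. Moreover $W_{h'}-W_h\ge h'-h$ for $h'>h$.

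For large $h$, the derivative $W_h'$ becomes positive. Then $W_h\to+\infty$, because $W_h''=1+n\kappa W_h^{-n-1}W_h'$. For $h\le0$, the solution reaches zero at a finite point $\zeta_h$, where $(W_h^{n+1})'=-(n+1)\kappa$.

Both behaviors are open in $h$. Hence, for some $h>0$, the solution is positive and nonincreasing on $\mathbb R$. It satisfies $W_h^n\le\kappa/\zeta$ for $\zeta>0$, so it tends to zero, and the ordering makes this $h$ unique.

The scaling $W\mapsto sW(\zeta/\sqrt s)$ multiplies $h$ by $s$ and $\kappa$ by $s^{n+1/2}$. **From now on, $\kappa$ is the unique value for which the separating solution has $h=1$.** We write $W=W_1$. Solutions with $h>1$ grow at $+\infty$, and those with $h<1$ reach zero.

### D. Results

Define the following positive constants, which depend only on $d$:
$$
\beta=\frac1{n-\frac12}=\frac{2(d-2)}{d+2},\qquad b=\frac{\phi(Y)}{\psi(Y)},\qquad \Gamma=\kappa\sqrt d\,Y^{d-1}b^{\,n+1/2},\qquad \mathcal A=\Big(\frac\beta\Gamma\Big)^{\beta}. \tag{8}
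$$

**Theorem 1.** *The time $T$ is finite. For $r>0$,*
$$
\lim_{t\to T}m(r,t)=M_*+\int_0^r\chi(r')\,r'^{d-1}dr',
$$
*with a peak mass $M_*\in(M_c,M_2]$ and a nonincreasing halo $\chi\ge0$. There is $\sigma=\sigma(d)>0$ such that exactly one of the following holds.*

*(a) Thin halo. One has $\chi(r)=O(r^{-d+\sigma})$ as $r\to0$. If $M_*<M_2$, then $\chi$ is bounded.*

*(b) Overflow. One has $M_*=M_2$, and*
$$
\chi(r)\sim\frac{\beta\mathcal A}{r^d\,|\ln r|^{1+\beta}}\qquad(r\to0), \tag{9}
$$
$$
d(T-t)\,\varrho(0,t)=a_c^n-\frac{n\,a_c^{n-1}\mathcal A+o(1)}{|\psi(Y)|}\left(\frac d{|\ln(T-t)|}\right)^{\beta}\qquad(t\to T). \tag{10}
$$

Let $X(\mu,t)$ be the value of $r^{d-2}u$ on the shell enclosing the mass $\mu$. This quantity is invariant under mass-preserving dilations. Let $X_a$ and $X_Q$ be the same function for $U_a$ and $Q$, with $X_Q=0$ for $\mu\ge M_2$.

**Theorem 2.** *Suppose that, for some $c>0$, $\varrho_0$ is continuous on a ball of mass larger than $M_2+c$, and*
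$$
X(\mu,0)\ge X_Q(\mu)+c\mu\qquad(0<\mu\le M_2+c). \tag{11}
$$
*Then alternative (b) holds. This applies in particular:*

*(i) if $\varrho_0$ is constant on a ball of mass larger than $M_2$;*

*(ii) if $\varrho_0=\Lambda f$, where the shape $f$ is $C^2$ near the origin and $\Lambda$ is large enough.*

The threshold in (i) is sharp, since (b) requires $M>M_2$.

## III. COLLAPSE DYNAMICS: THE CORE

### A. Comparison arguments

**Lemma 1.**

*(i) If $m(r_1,t_1)\ge M_1>M_c$, then $T-t_1\le C(M_1)\,r_1^d$. In particular, $T<\infty$.*

*(ii) If $m\le M_c$ at a fixed $r>0$ for all late times, then $u$ is bounded. If this holds at a fixed $y>0$, then $U$ is bounded.*

*(iii) If $m\le M_c/2$ at $y=\eta$ during $[\tau_1,\tau_1+1]$, then $U(0,\tau_1+1)\le C(\eta)$.*

*Proof.* (i) Choose $a$ with $\mathcal M(a)\le M_1$. Since $m$ is concave in $r^d$,
$$
m(r,t_1)\ge M_1\min\{1,(r/r_1)^d\}\ge m_a\big(r/(Cr_1)\big)
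$$
for some $C=C(M_1)$. The self-similar solution with the latter datum collapses after a time $(Cr_1)^d/d$.

(ii) Let $m_L$ be the Lane–Emden mass profile of radius one. Then $m_L(r/\ell)$ solves (2), and $m_L(y/\ell)$ is a supersolution of (3). Compare on $[0,\ell]$, with $\ell$ small enough to ensure the initial ordering.

(iii) Compare with $\frac12m_L(y/\ell)$ on $y\le\ell$, where $\ell^d=c(\tau-\tau_1)$ and $c\le\eta^d$. Since $m_L(z)\ge M_cz^d$ for $z\le1$, this is a supersolution when $c\le d(2^{-1/n}-\frac12)M_c$. ∎

Monotonicity gives $\varrho\le dM/r^d$. Testing (1) with a smooth cutoff $\theta(r/R)$, equal to one near the origin, therefore gives
$$
\Big|\frac d{dt}\int\theta(r/R)\,dm\Big|\le CR^{-d}. \tag{12}
$$
Hence the limit in Theorem 1 exists and has total mass $M$. Lemma 1(ii) gives $M_*\ge M_c$. If $\chi\not\equiv0$, monotonicity also gives $\varrho\ge c>0$ near the origin for $t$ near $T$. In that case $U$ is positive and smooth on bounded sets at late times.

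Along a shell, the quantity $G=y^d-\mu$ obeys
$$
G_\tau=dG+d\,y^{d-1}|U_y|. \tag{13}
$$
Thus $\lambda^dG$ is nondecreasing, and its limit is $r(\mu,T)^d$. For $\mu<M_*$ this limit is zero, so $G\le0$. With $y_*=M_*^{1/d}$, it follows that $m(y_*,\tau)\ge M_*$.

Conversely, take $R=L\lambda$ in (12), and let $\tau\to\infty$ and then $L\to\infty$. This gives $\limsup m(y,\tau)\le M_*$ for every $y$. Therefore
$$
M_*\le m(y,\tau)\to M_*\qquad(y\ge y_*). \tag{14}
$$

Put $y_1=y_*+1$ and define the *excess mass*
$$
\varepsilon(\tau)=m(y_1,\tau)-M_* .
$$
Since $v(y_1,\tau)>0$ at late times, $\varepsilon$ eventually decreases to zero.

**Lemma 2.** *Suppose that $\chi\not\equiv0$ and $U(y_0,\tau)\to0$ for some $y_0<y_*$. Then $U(y_2,\tau)=O(e^{-(d-2)\tau})$ for every $y_2\in(y_0,y_*)$. In particular, $\chi$ is bounded.*

*Proof.* On $[y_0,y_2]$ we have $m\to M_*$, so $m/y^{d-1}-y\ge b_0>0$ at late times. Let $x=y_2-y$ and $\bar U=f(\tau)+cx^3$, with $f$ and $c$ small and positive. At a first contact of $U$ with $\bar U$, Eq. (4) gives
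$$
U_\tau\le\frac{\bar U}n(6cx+\bar U^n-d)-\frac32b_0cx^2\le-(d-2)f+Cf^2.
$$
This includes contact at $x=0$, where $U_y\le0$ forces $U_y=0$ and $U_{yy}\le0$. Choose $f'=-(d-2)f+2Cf^2$, and start late enough that $U<\bar U$ initially and at $y_0$. No contact can then occur. ∎

### B. Identification of the core

**Proposition 1.** *One has $M_c<M_*\le M_2$, and $U\to U_a$ uniformly, where $\mathcal M(a)=M_*$. The convergence is smooth locally in $|y|<R_a$.*

*Proof.* Appendix B shows that $D=\int_0^{y_1}v^2dm$ is integrable in $\tau$. Since $\int_0^{y_1}|m_\tau|\,dy\le C\sqrt D$, the variation of $m$ in $L^1(0,y_1)$ over unit time intervals tends to zero. Every limit point $m_\infty$ is thus reached along a sequence $\tau_j$ with $D(\tau_j)\to0$.

By Helly's theorem, we may assume that $U(\cdot,\tau_j)\to U_\infty$ on $(0,y_1)$. In the limit,
$$
y^{d-1}P_\infty'=U_\infty^n\,(y^d-m_\infty),
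$$
and $U_\infty=0$ beyond $y_*$ by (14). If $U_\infty\equiv0$, the limit is a point mass $M_*$.

Otherwise, $U_\infty'=y-m_\infty/y^{d-1}$ near the origin. Then $m_\infty(0^+)=0$, since a positive value would give the nonintegrable density $U_\infty^n\ge cy^{-d}$. Lemma 1(iii) shows that $U_\infty$ is bounded. Hence $U_\infty=U_a$ with $\mathcal M(a)=M_*$.

The limit set is connected and has at most two elements, so $m$ converges. We now exclude the point mass. If $M_*>M_c$, it contradicts Lemma 1(i), applied with $r_1$ a small multiple of $\lambda$.

If $M_*=M_c$, then $\chi\not\equiv0$. Lemma 2 and the lower bound on $\varrho$ give $U^n\asymp e^{-d\tau}$ locally in $(0,y_*)$. For a smooth $\theta\ge0$ of unit integral supported in that interval, at late times
$$
\frac d{d\tau}\int\theta m\,dy=\int\big[\theta U^n(m-y^d)-(y^{d-1}\theta)'P\big]dy>0,
$$
because $P=o(U^n)$. Thus $\int\theta m\,dy$ increases to $M_c$. By Lemma 1(ii), $U$ is bounded, which is a contradiction.

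Finally, Lemma 1(iii) bounds $U$. Monotonicity gives uniform convergence away from the origin, and parabolic regularity gives smooth convergence where $U_a>0$. ∎

If $M_*<M_2$, then $y_*^d=R_a^d-R_a^{d-1}U_a'(R_a)>R_a^d$, so $\chi$ is bounded by Lemma 2. To prove Theorem 1, we may therefore assume that **$M_*=M_2$ and $\chi\not\equiv0$**. In particular $y_*=Y$.

## IV. THE MARGINAL CASE

### A. Control of the edge

Let $p=U-Q$, $w=m-m_{a_c}$ and $x=Y-y$. For $y<Y$,
$$
p_\tau=\frac Un(\Delta p+U^n-Q^n)+U_y\Big(p_y+\frac w{y^{d-1}}\Big),\qquad w_\tau=y^{d-1}U^n\Big(p_y+\frac w{y^{d-1}}\Big). \tag{15}
$$
These equations degenerate at $x=0$. The next lemma, proved in Appendix C, controls that region. Its uniformity as $k\to0$ will be needed.

**Lemma 3.** *There are small constants $\eta,c_0>0$ and $0<k_0<\min\{\frac12,n-1\}$, depending only on $d$, with the following property. Let $0<k\le k_0$, and let $A(\tau)>0$ be continuous on a late time interval. Suppose that:*

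- *$Ae^{c_0k\tau}$ is nondecreasing and $B:=A^{2/(2+k)}\le c_0k$;*
- *$|w|\le A$ for $0\le x\le\eta$;*
- *$|p|<A/2$ at $x=\eta$, and also on $0\le x\le\eta$ at the initial time.*

*Then $|p|\le A(B+x^2)^{-k/2}$ for $0\le x\le\eta$ throughout the interval.*

We measure the distance to the marginal profile by
$$
N(\tau)=\sup_{y\le Y-\eta}|p|+\sup_{y\le Y+1}|w|.
$$
It tends to zero by Proposition 1. For a number $\sigma\in(0,c_0k_0]$ to be fixed below, introduce the envelope
$$
A(\tau)=\max\Big\{A_0e^{-\sigma(\tau-\tau_0)},\ 3\sup_{\tau'\ge\tau_0}N(\tau')\,e^{-\sigma(\tau-\tau')_+}\Big\}.
$$
Then $A$ decreases to zero, $Ae^{\sigma\tau}$ is nondecreasing, and
$$
A(\tau+1)\le\max\Big\{e^{-\sigma}A(\tau),\ 3\sup_{\tau'\ge\tau}N(\tau')\Big\}. \tag{16}
$$

Choose $A_0$ small and then $\tau_0$ large. Lemma 3 applies with $k=k_0$. With $1+\nu=2n/(2+k_0)>1$, it gives
$$
|p|\le CA\,x^{-k_0}\quad(y<Y),\qquad U^n\le A^{1+\nu}\quad(y\ge Y). \tag{17}
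$$
Integrating these bounds in $y$, and testing (3) with a smooth function supported in $(Y,Y+1)$, we obtain
$$
|w(y,\tau)-\varepsilon(\tau)|\le CA\,x_+^{1-k_0}+CA^{1+\nu},\qquad 0\le\varepsilon(\tau)-\varepsilon(\tau+1)\le CA(\tau)^{1+\nu}, \tag{18}
$$
for $y\le Y+1$.

### B. Linear response of the core

On functions $f$ vanishing at $0$ and $Y$, consider the forms
$$
\mathfrak a(f)=\int_0^Y\frac{f'^2\,dy}{n\,y^{d-1}Q^{n-1}},\qquad \mathfrak b(f)=\int_0^Y\frac{f^2\,dy}{y^{d-1}},
$$
in the space $\mathcal H=L^2(y^{1-d}Q^{-n}dy)$. Hardy's inequality at each endpoint gives
$$
\int_0^Y f^2\,y^{-d-1}Q^{-n}\,dy\le C\,\mathfrak a(f).
$$
Hence $\mathfrak a$ is coercive, compactly supported functions are dense in its domain, and $\mathfrak b$ is compact relative to it.

Let $\mathcal L$ be the self-adjoint operator associated with $\mathfrak a-\mathfrak b$. A solution of $\mathcal Lf=0$ with $f(0)=0$ is a multiple of $\psi$. Since $\psi(Y)\ne0$, the kernel is trivial. By the Fredholm alternative, the spectrum of $\mathcal L$ has a positive distance from zero. We fix $\sigma$ smaller than this distance.

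**Lemma 4.** *As $\tau\to\infty$,*
$$
p=\frac{\varepsilon(\tau)}{\psi(Y)}\,\phi+o(A) \tag{19}
$$
*locally uniformly on $[0,Y)$. Moreover $N\le C_0\varepsilon+o(A)$ for a constant $C_0$.*

*Proof.* Let $\tau_j\to\infty$, and divide $p$, $w$ and $\varepsilon$ at time $\tau_j+s$ by $A(\tau_j)$. By (17), the normalized $p$ is bounded by $Ce^{\sigma|s|}x^{-k_0}$.

Equation (15) is uniformly parabolic on compact subsets of $|y|<Y$. A subsequence therefore converges locally to a solution $(p_\infty,w_\infty)$ of the linearized equations, defined for all $s\in\mathbb R$. It satisfies $\partial_yw_\infty=ny^{d-1}Q^{n-1}p_\infty$ and $w_\infty(0,s)=0$. By (18), the normalized $\varepsilon$ tends to a constant $e_\infty$, the normalized $w$ converges uniformly in $y$, and $w_\infty(Y,s)=e_\infty$.

The function $f=w_\infty-e_\infty\psi/\psi(Y)$ vanishes at both endpoints. It satisfies $\mathfrak a(f(s))\le Ce^{2\sigma|s|}$ and $f_s=-\mathcal Lf$. A nonzero spectral component would grow faster than $e^{\sigma|s|}$ in one time direction. Hence $f=0$, which gives both assertions. ∎

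### C. Fast or slow relaxation

Let $q_j=\varepsilon(j)/A(j)$ for large integers $j$, and put $q_*=e^{-\sigma}/(6C_0)$. If $q_j\le q_*$, then (16), Lemma 4 and the monotonicity of $\varepsilon$ give $A(j+1)=e^{-\sigma}A(j)$. In all cases, (18) gives
$$
q_{j+1}\ge\big(q_j-o(1)\big)\,\frac{A(j)}{A(j+1)}. \tag{20}
$$
There are two possibilities.

*Fast case: $q_j\le q_*$ for all large $j$.* Then $\varepsilon\le N\le Ce^{-\sigma\tau}$. By (13), the shell located at $y_1$ at time $\tau$ has final radius at least $\lambda/2$. The halo mass inside $r=\lambda/2$ is thus at most $C\lambda^\sigma$. Since $\chi$ is nonincreasing, alternative (a) follows.

*Slow case: $q_j>q_*$ for arbitrarily large $j$.* At late times, (20) shows that $q_j>q_*$ implies $q_{j+1}\ge q_*/2$. It also shows that $q_*/2\le q_j\le q_*$ implies $q_{j+1}\ge q_j$. Hence $q_j\ge q_*/2$ from some index on, and
$$
A\asymp\varepsilon,\qquad 0\le\varepsilon(\tau)-\varepsilon(\tau+1)\le C\varepsilon(\tau)^{1+\nu}. \tag{21}
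$$
We now show that the slow case is alternative (b).

## V. OVERFLOW AND FORMATION OF THE HALO

### A. Matching the core to the rim

Put $\delta=b\varepsilon$ and $\ell=(\delta/d)^{1/2}$, and define
$$
V(\zeta,\tau)=U(Y+\ell\zeta,\tau)/\delta.
$$
Let $\overline V(\zeta)$ and $\underline V(\zeta)$ be the upper and lower limits of $V(\zeta',\tau)$ as $\zeta'\to\zeta$ and $\tau\to\infty$.

**Lemma 5.** *One has $0\le\underline V\le\overline V\le\frac12\min(\zeta,0)^2+C$. Both $\overline V-\zeta^2/2$ and $\underline V-\zeta^2/2$ tend to $1$ as $\zeta\to-\infty$.*

*Proof.* Fix a large $\tau_1$. Set $\delta_1=\delta(\tau_1)$ and $\tau_-=\tau_1-\delta_1^{-\nu/2}$. By (21), $\varepsilon^{-\nu}$ increases by at most a constant per unit time. Hence $\tau_-\to\infty$, and $\delta/\delta_1\to1$ uniformly on $[\tau_-,\tau_1]$.

Apply Lemma 3 on this interval with $k=1/|\ln\delta_1|$ and with amplitude
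$$
C\delta_1+\delta_1^{1/2}e^{-c_0k(\tau-\tau_-)}.
$$
The initial condition holds because the previous application gave $|p|\le C\delta_1^{2/(2+k_0)}$. At $\tau_1$ the amplitude is $O(\delta_1)$, and so is its power $2/(2+k)$. Thus at all late times
$$
|p|\le C\delta. \tag{22}
$$
Together with the monotonicity of $U$, this proves the first assertion.

Next fix $\eta'\le\eta$. On $K\sqrt{\delta_1}\le x\le\eta'$, compare $|p-\delta_1|$ with
$$
g=C_1\delta_1(2\eta'-x)+F(\tau)\,x^{-k_0},\qquad F=C_2\delta_1\big(\delta_1^{k_0/2}+e^{-c_0k_0(\tau-\tau_-)}\big).
$$
Choose $K$ and $C_1$ large, and then $C_2$ large, all independently of $\eta'$. By (19) and (22), $|p-\delta_1|<g$ on the parabolic boundary once $\tau_1$ is large.

At a first contact $p-\delta_1=\pm g$, Eq. (22) gives $g\le C\delta_1$. The ratios $U/(\frac d2x^2)$ and $U_x/(d\,x)$ are then close to one. Since $(k_0+1)/(2n)<3/4$, Eq. (15) yields
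$$
\pm p_\tau\le-\frac d8k_0F\,x^{-k_0}-(C_1-C)\,\delta_1x<g_\tau .
$$
So no contact occurs. At $\tau_1$ we obtain
$$
|p/\delta_1-1|\le2C_1\eta'+C\big(\sqrt{\delta_1}/x\big)^{k_0}.
$$
Let $\tau_1\to\infty$ and then $\eta'\to0$. ∎

### B. The boundary layer

**Lemma 6.** *$V(\cdot,\tau)\to W$ locally uniformly as $\tau\to\infty$.*

*Proof.* We use the half-relaxed limit method of Barles and Perthame [18]. Freeze $\delta$ and $\ell$ at a late time $\tau_1$, and write $\tau=\tau_1+s$. For bounded $\zeta$ and $s$,
$$
y-m/y^{d-1}=\sqrt{d\,\delta}\,\big(\zeta+o(1)\big).
$$
Equation (4) becomes
$$
V_s/d=E[V]+o(1)\,(1+|V_\zeta|),\qquad E[V]=\frac Vn(V_{\zeta\zeta}-1)+V_\zeta(V_\zeta-\zeta).
$$

Suppose that a smooth $\varphi$ touches $\overline V$ strictly from above. Maximizing $V-\varphi-s^2$ along a sequence of times realizing the upper limit gives $E[\varphi]\ge0$ at the contact point. Likewise, $E[\varphi]\le0$ where $\varphi$ touches $\underline V$ from below. Thus $\overline V$ and $\underline V$ are a viscosity subsolution and supersolution of $E=0$.

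Each $W_h$ solves $E=0$. The equation is nondegenerate at positive values, so Hopf's strong maximum principle applies at any positive contact with $W_h$.

For large $h$ we have $W_h\ge\zeta^2/2+h/2\ge\overline V$. Decrease $h$. As long as $h>1$, Lemma 5 keeps the two graphs apart at both infinities. A first contact would therefore occur at a finite point. It would force $\overline V\equiv W_h$, contradicting the limit at $-\infty$. Hence $\overline V\le W$.

For $h<1$, extend $W_h$ by zero beyond $\zeta_h$. For very negative $h$, Lemma 5 gives $W_h\le\underline V$. Increase $h$. A first contact at $\zeta<\zeta_h$ is excluded as before. Suppose instead that $\underline V(\zeta_h)=0$. Since $W_h$ has infinite slope there, $\varphi=K(\zeta_h-\zeta)$ touches $\underline V$ from below for every $K>0$. But $E[\varphi]=K(K+\zeta_h)>0$ at that point for large $K$. Hence $W_h\le\underline V$ for all $h<1$, and $W\le\underline V$. ∎

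### C. The overflow rate

Define
$$
J=\kappa\sqrt d\,Y^{d-1}\delta^{n+1/2}=\Gamma\varepsilon^{n+1/2}.
$$
In the frozen variables, Eq. (3) reads
$$
m_s=\frac J\kappa\Big[\frac{(V^{n+1})_\zeta}{n+1}-\zeta V^n+o(1)\Big]
$$
in the sense of distributions in $\zeta$. By Lemma 6 and (7), the bracket tends to $-\kappa$. Also $m_\zeta=J(W^n+o(1))/(\kappa d)$. Consequently, uniformly for bounded $\zeta$ and $s$,
$$
m(Y+\ell\zeta,\tau_1+s)-m(Y,\tau_1)=J\Big[-s+\frac1{\kappa d}\int_0^\zeta W^n+o(1)\Big]. \tag{23}
$$

Let $\tilde\varepsilon=m(Y,\tau)-M_2$. By (18) and (21), $\tilde\varepsilon\sim\varepsilon$. Equation (23) gives $\tilde\varepsilon(\tau)-\tilde\varepsilon(\tau+1)\sim\Gamma\tilde\varepsilon^{1+1/\beta}$. The unit increments of $\tilde\varepsilon^{-1/\beta}$ therefore tend to $\Gamma/\beta$. Hence
$$
\varepsilon(\tau)\sim\mathcal A\,\tau^{-\beta},\qquad J(\tau)\sim\beta\mathcal A\,\tau^{-1-\beta}. \tag{24}
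$$
Since $d(T-t)\varrho(0,t)=U(0,\tau)^n$, Eq. (19) at $y=0$ now gives (10).

### D. The halo at the collapse time

It remains to follow the spilled matter until $t=T$. Fix a large $L$, and evaluate $\delta,\ell,J,\lambda$ at a late time $\tau_1$. Consider the shells
$$
\mu=m(Y+\ell L,\tau_1)+J\theta/d,\qquad 0\le\theta\le2.
$$
In this subsection, $o(1)$ refers to the limit $\tau_1\to\infty$ followed by $L\to\infty$.

Equation (7) gives $\zeta W^n=\kappa+(W^{n+1})'/(n+1)$. Thus $\int_L^\zeta W^n=\kappa\ln(\zeta/L)+o(1)$ for $\zeta\ge L$. By (23), the shell $\theta$ lies at $\zeta=Le^\theta(1+o(1))$. Therefore
$$
G(\mu,\tau_1)=G_1e^\theta(1+o(1)),\qquad G_1=d\,Y^{d-1}\ell L.
$$
Integrating (13), we find
$$
\mathcal F(\theta):=\frac{r(\mu,T)^d}{\lambda^dG_1}=e^{\theta+\mathcal R(\mu)+o(1)},\qquad \mathcal R(\mu)=d\int_{\tau_1}^\infty\frac{y^{d-1}|U_y|}G\,d\tau\ge0. \tag{25}
$$

We show that the pressure correction $\mathcal R$ is small on average. At time $\tau_1+s$, Eq. (13) gives $G\ge G_-:=cL\sqrt\delta\,e^{ds}$ on these shells. Since $U$ is nonincreasing and $\mu\ge M_2$,
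$$
U^nG\le U^n(y^d-Y^d)\le d\,[\mu-m(Y,\tau_1+s)]\le H:=CJ(\ln L+s).
$$
The last step sums (23) over unit time intervals and uses that $J$ is nonincreasing.

Now $y^{2d-2}/G\le C(G^{-1}+G^{1/n})$ and $G^{1/n}\le H^{1/n}/U$. Taking $U$ as the integration variable, we obtain
$$
\int\frac{y^{d-1}|U_y|}G\,d\mu\le C\int_0^{(H/G_-)^{1/n}}\Big(\frac{U^n}{G_-}+H^{1/n}U^{n-1}\Big)dU\le CH^{1+1/n}\big(G_-^{-2-1/n}+G_-^{-1}\big).
$$
Integrate in $s$ and use $J^{1/n}\asymp\delta^{1+1/(2n)}$. For large $\tau_1$, this gives
$$
\int_0^2\mathcal R\,d\theta\le C(\ln L)^{1+1/n}L^{-2-1/n}.
$$

Hence $\mathcal F\to e^\theta$ in measure. The function $\mathcal F$ is convex, because $\chi$ is nonincreasing. It follows that $\mathcal F$ and its one-sided derivatives converge to $e^\theta$ locally uniformly on $(0,2)$. On the other hand, $\partial_\mu r^d=d/\chi$ gives
$$
\frac{\mathcal F'}{\mathcal F}=\frac J{r^d\chi(r)}.
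$$
In particular, $r^d\chi(r)=J(\tau_1)(1+o(1))$ at the radius $r=\lambda(eG_1)^{1/d}$.

For fixed $L$, this radius depends continuously on $\tau_1$ and tends to zero. By (24), it satisfies $|\ln r|\sim\tau_1$. Letting $L\to\infty$ proves (9), and completes the proof of Theorem 1. ∎

## VI. INITIAL CONDITIONS THAT OVERFLOW

### A. A scale-invariant comparison principle

Comparison of mass profiles is poorly suited to this question, because ordered solutions usually collapse at different times. We compare the functions $X$ instead. We have
$$
\partial_\mu\ln r=X^{-n},\qquad \partial_t\ln r=-r^{-d}\,\mathcal G,\qquad \mathcal G=\mu+X^nX_\mu-(d-2)X.
$$
Cross differentiation gives
$$
n\,y^dX_\tau=\mathcal K[X]:=X^{n+1}\mathcal G_\mu-dX\mathcal G. \tag{26}
$$
For the profiles (5), $\mathcal G=y^d$ and $\mathcal K[X_a]=0$. We treat $y=y(\mu,\tau)$ as a given coefficient, determined by the solution.

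**Lemma 7.** *Let $\underline X$ be continuous for $0\le\mu\le\mu_1(\tau)$, where $\mu_1\le M_2+c$ is continuous. Suppose that it equals $X_{a(\tau)}$ near $\mu=0$, with $a(\tau)$ smooth, and that it is nonpositive at $\mu_1$. Suppose also that, where positive, it is smooth and satisfies $ny^d\underline X_\tau\le\mathcal K[\underline X]$ and $\underline X_\tau\le0$. If $X\ge\underline X$ at $t=0$, this remains true for $t<T$.*

*Proof.* Write $X^{-2n-1}\mathcal K[X]=X_{\mu\mu}+f(\mu,X,X_\mu)$, where
$$
f(\mu,X,q)=\frac{nq^2}X+\frac{1-2(d-1)q}{X^n}-\frac{d\,\mu}{X^{2n}}+d(d-2)X^{1-2n}.
$$
On a bounded $\tau$ interval, consider a first zero of $X-\underline X+\epsilon e^{\Lambda\tau}$. At such a point $0<X<\underline X$ and $X_\mu=\underline X_\mu$. The equation and the two inequalities for $\underline X$ give
$$
n\,y^dX^{-2n-1}\Lambda\le\partial_Xf(\mu,\tilde X,\underline X_\mu)\qquad\text{for some }\tilde X\in[X,\underline X].
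$$

As $\mu\to0$, both $X$ and $\underline X$ are equivalent to $(d\mu)^{1/n}$, and $\underline X_\mu\sim(d-2)\underline X^{1-n}$. Substitution gives $\tilde X^{2n}\partial_Xf\to-2d$, which excludes small $\mu$. For the remaining $\mu$, the coefficient of $\Lambda$ is bounded below and the right side is bounded. A large $\Lambda$ thus gives a contradiction. Let $\epsilon\to0$. ∎

### B. Proof of Theorem 2

First take $\underline X=X_Q$. For $0<\mu'<\mu''<M_2$, the quantity
$$
\ln\frac{r(\mu'',t)}{r(\mu',t)}=\int_{\mu'}^{\mu''}X^{-n}d\mu
$$
then stays bounded. All these shells collapse together, so $M_*=M_2$. Since $M>M_2$, also $\chi\not\equiv0$. It remains to exclude the fast case of Sec. IV C.

Let $a=a_c-\alpha(\tau)$, where $\alpha'=-\sigma\alpha/2$ and $\alpha>0$ is initially small. We use the profile $U_a$ for $x=Y-y\ge\sqrt\alpha$. It satisfies $U_a=Q-\alpha\phi+o(\alpha)$ in $C^1[0,Y]$. At fixed $\mu$,
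$$
\partial_aX_a=\frac{\Omega_a}{y^2U_a^n},\qquad \Omega_a=y^dU_a^n\phi_a-Z_a\psi_a,\qquad Z_a=(d-2)U_a+yU_a'. \tag{27}
$$

Appendix A shows that $\Omega_{a_c}/y^{d+2}$ is negative on $[0,Y)$. This persists on compact subsets for $a$ near $a_c$. For small $x\ge\sqrt\alpha$ we have $Z_a\le-c'x$, so (6) gives $\Omega_a\le-c''x$. Consequently $\partial_\tau X_a<0$ on the whole range, and
$$
\partial_\tau X_a\le-c_1\alpha^{3/2-n}\qquad\text{where }x\asymp\sqrt\alpha. \tag{28}
$$

We now cut off $X_a$ near the rim. Put $s_0=Y^{d-2}(|\phi(Y)|+d)$. Choose a smooth $g$ with $g'\ge1$, $g(s_0)=0$, and $g(s)=s$ for $s\ge2s_0$. Define
$$
\underline X=X_a\quad(x\ge Y/2),\qquad \underline X=\alpha\,g(X_a/\alpha)\quad(\sqrt\alpha\le x\le Y/2).
$$
This function is smooth for $\mu>0$, is at most $X_a$, and is negative at $x=\sqrt\alpha$. Where it coincides with $X_a$, the inequalities of Lemma 7 hold.

The remaining points with $\underline X>0$ have $x\asymp\sqrt\alpha$ and $X_a\asymp\alpha$. There $\partial_\mu X_a=O(\alpha^{1/2-n})$, and $\mathcal K[X_a]=0$ gives $\partial_\mu^2X_a=O(\alpha^{-2n})$. The derivatives of $\underline X$ obey the same bounds. Hence
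$$
\mathcal K[\underline X]=O(\alpha),\qquad \underline X_\tau\le-c_1\alpha^{3/2-n}+C\alpha.
$$
At these points $\mu\ge M_2/2$. By Proposition 1, the coefficient $y(\mu,\tau)$ is then bounded below for all times. Since $3/2-n<1$, both inequalities of Lemma 7 hold when $\alpha$ is initially small enough.

The initial ordering follows from (11). Indeed, $|\partial_aX_a|\le C\mu$ near $\mu=0$, and elsewhere $X_a\to X_Q$ uniformly on a range of masses ending at $M_2+O(\alpha)$.

Lemma 7, evaluated at $\mu=M_2/2$, now gives
$$
CN(\tau)\ge X-X_Q\ge X_a-X_Q\ge c_2e^{-\sigma\tau/2}
$$
at late times. This excludes $N=O(e^{-\sigma\tau})$, so alternative (b) holds.

For the two examples, note that $Q$ is strictly decreasing with $Q''(0)<0$. Hence, for some $c>0$,
$$
(d\mu)^{1/n}-X_Q\ge2c\mu\qquad\text{on }(0,M_2+1].
$$
A uniform density has $X=(d\mu)^{1/n}$, which gives (i). For $\varrho_0=\Lambda f$ and $\mu\le M_2+1$, we have $r^d\le C\mu/\Lambda$ and $X^n\ge d\mu\,(1-Cr^2)$. Thus $X\ge(d\mu)^{1/n}-C\Lambda^{-2/d}\mu$, which gives (ii). ∎

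## VII. CONCLUSIONS AND PERSPECTIVES

At the critical index, the only halo of a nonincreasing solution that is not smaller than $r^{-d}$ by a power of $r$ is the universal halo (9). The mass $M_2$ is the capacity of the collapsing core, and the logarithm records the slow discharge of its excess.

For the chemotaxis model $\rho_t=\nabla\cdot(\nabla\rho^{2-2/d}-\rho\nabla c)$, $\Delta c=-\rho$, it suffices to set $\rho=(n+1)^{d/2}\varrho$ and rescale time. In $d=3$ the overflowing aggregate has mass $32\pi M_2$, and the surrounding density is asymptotic to $\frac{16}5\mathcal A\,r^{-3}|\ln r|^{-7/5}$.

In $d=3$, the right side of (9) has apparent exponent $3-7/(5|\ln r|)$. This equals $2.8$, the value reported in [2], near $r=10^{-3}$. The agreement is only indicative, since we have not estimated the next term and have worked without a confining box.

We have not determined the sharp thin halo when $M_*=M_2$. Extending (9) to nonmonotone or nonradial data also remains to be done.

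## APPENDIX A: VARIATION OF THE PROFILES

Let $L_a=\Delta+nU_a^{n-1}$. Direct computation gives
$$
L_a\phi_a=0,\qquad L_aU_a=d+(n-1)U_a^n,\qquad L_aZ_a=d^2.
$$
For $a>a_c$, it is proved in Sec. 3 of [10] that $\phi_a$ has exactly one zero in $(0,R_a)$, and that $\phi_a(R_a)<0$. Zeros are simple, so by continuity $\phi$ has at most one zero in $(0,Y)$.

Since $Q(Y)=Q'(Y)=0$, Green's identity gives
$$
\int_0^Y\phi\,[d+(n-1)Q^n]\,y^{d-1}dy=0.
$$
Thus $\phi$ has exactly one zero $y_0\in(0,Y)$. Suppose that $\phi(Y)=0$. Green's identity with $Z_{a_c}$ would give $\int_0^Y\phi\,y^{d-1}dy=0$, and then
$$
\int_0^Y\phi\,[Q^n-Q^n(y_0)]\,y^{d-1}dy=0.
$$
This is impossible, since the integrand is positive almost everywhere. Hence $\phi(Y)<0$.

Since $\psi_a'=ny^{d-1}U_a^{n-1}\phi_a$, the function $\psi_a$ first increases from zero and then decreases. Using $Z_a'=y(d-U_a^n)$ and $n(d-2)=d$ in (27), we find
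$$
\Omega_a(y)=-d\int_0^y y'\psi_a(y')\,dy'.
$$
If $\psi_a(R_a)\ge0$, this makes $\Omega_a(R_a)$ negative. But (27) would give $\Omega_a(R_a)=-R_aU_a'(R_a)\psi_a(R_a)\ge0$. This contradiction completes the proof of (6).

Finally, $\psi$ changes sign exactly once, and $\Omega_{a_c}$ vanishes at $0$ and $Y$. Hence $\Omega_{a_c}<0$ between these points. Near the origin it is asymptotic to a negative multiple of $y^{d+2}$.

## APPENDIX B: FREE ENERGY AND VIRIAL IDENTITY

Define
$$
\mathcal E=\int_0^{y_1}\Big[\frac{nU}{n+1}-\frac m{(d-2)y^{d-2}}-\frac{y^2}2\Big]dm,\qquad I=\int_0^{y_1}y^2\,dm.
$$
Suppose first that $\chi\not\equiv0$, so that $U$ is smooth on $[0,y_1]$ at late times. Differentiating along the shells, whose velocity is $v$, and integrating by parts, we obtain
$$
\mathcal E'=-D+\varepsilon'\Big[U-\frac m{(d-2)y^{d-2}}-\frac{y^2}2\Big]_{y=y_1},
$$
$$
\tfrac12I'=(d-2)\mathcal E+\tfrac d2I-y_1^dP(y_1)+\tfrac12y_1^2\varepsilon'.
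$$
If $\chi\equiv0$, all the mass lies in $y\le y_*$ by (14), and the boundary terms vanish. The two relations, the first with $\le$, then follow from the free energy inequality and the virial identity.

The bracket, $I$ and $P(y_1)$ are bounded, and $\varepsilon'$ is integrable. By the second relation, the averages of $\mathcal E$ over unit time intervals are bounded below. The first then gives $\int^\infty D\,d\tau<\infty$.

## APPENDIX C: PROOF OF LEMMA 3

Set
$$
S=B+x^2,\qquad \xi=x^2/S,\qquad g=Ae^{-\Lambda x}S^{-k/2}.
$$
We shall choose $\Lambda\ge1$ and $\eta$ so that $\Lambda\eta\le\frac12$ and $S\le1$. Then $g>A/2$ and
$$
\tfrac12(1-\xi)^2\le g/S\le1-\xi.
$$
Moreover $0<\partial\ln g/\partial\ln A\le1$, so $ge^{c_0k\tau}$ is nondecreasing in time.

Suppose that $|p|<g$ first fails at a point where $p=\pm g$. Then $\pm p_\tau\ge-c_0kg$ there. This point is not at $x=0$: upper contact would give $U_y>0$, and lower contact would give $U<0$. It is therefore an interior point.

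We have $Q=\frac d2x^2+O(x^3)$, $Q_x=d\,x+O(x^2)$, and
$$
\frac{g_x}g=-\frac{kx}S-\Lambda,\qquad \frac{g_{xx}}g=\frac{k[(k+2)\xi-1]+2k\Lambda x}S+\Lambda^2.
$$
At the contact, $0<U\le CS$ and $|w|\le2g$. Equation (15) gives
$$
\pm\frac{p_\tau}g\le k\,\Xi-d\Lambda x+C\big(k^2+x+k\Lambda x+\Lambda^2S\big),\qquad \Xi=\frac U{nS}(2\xi-1)-d\,\xi,
$$
where $C\ge1$ depends only on $d$.

For small $\eta$, we claim that $\Xi\le-1/24$.

- If $\xi\ge\frac12$, then $U/S\le\frac d2\xi+\frac12+O(\eta)$. Hence $\Xi\le-\frac14+O(\eta)$.
- If $\frac14\le\xi\le\frac12$, then $\Xi\le-d/4$.
- If $\xi\le\frac14$, then $g/S\ge\frac14$. At an upper contact, $\Xi\le-1/(8n)\le-1/24$. At a lower contact, $g<Q\le d\,x^2$, so $\Xi\le-d\,\xi\le-\frac14$.

Now choose $\Lambda=C$, $k_0\le1/(100C)$, $\eta\le1/(2C^2)$ and $c_0\le1/(100C^3)$. The terms containing $x$ or $x^2$ have a nonpositive sum. The remaining terms give
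$$
\pm p_\tau/g\le-k/50<-c_0k,
$$
which is a contradiction. ∎
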